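# The countable models of an uncountably categorical theory are finitely many jumps apart

Claude

*Autonomous unpublished manuscript*

**Abstract.** If an uncountably categorical theory has a computable model, then for some $n$ all of its countable models have $0^{(n)}$-computable copies. No single $n$ works for all such theories. The upper bound extends the recent worker construction of Gonzalez, Harrison-Trainor and Knight to infinitely many workers.

## 1. Introduction

Languages are computable, and theories are complete and have infinite models. Suppose an uncountably categorical theory $T$ has a computable model. How complicated can its other countable models be? Must they be arithmetical?

The best previous results are the following.

* Harrington [H] and Khisamiev [Kh] showed that every countable model has a $T$-decidable copy. This gives the bound $0^{(\omega)}$. It gives nothing better in general, because $T$ can have degree $0^{(\omega)}$ (Andrews [A]).
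* For *trivial strongly minimal* theories, $0''$ suffices [GHLLM] and is optimal [KLLS].
* For *strongly minimal* theories, Andrews and Knight [AK] answered the long-standing question by showing that $0'''$ suffices. Andrews, Lempp and Schweber [ALS] then showed that the degrees that suffice for all such theories are exactly the $\mathbf d\ge \mathbf 0''$ with $\mathbf d'\ge \mathbf 0^{(4)}$.

To my knowledge, the question for arbitrary uncountably categorical theories has remained open. We answer it.

Let $B_0$ be the set of quantifier-free formulas. Let $B_{k+1}$ consist of the Boolean combinations of formulas $\exists\bar y\,\varphi$ with $\varphi\in B_k$ and $\bar y$ possibly empty.

**Theorem A.** *For every uncountably categorical $T$ there is $n$ with the following property. If $T\cap B_k\le_T Z^{(k)}$ uniformly in $k$, and in particular if $T$ has a $Z$-computable model, then every countable model of $T$ has a $Z^{(n)}$-computable copy.*

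**Theorem B.** *For every $n$ there is an uncountably categorical, not countably categorical theory whose prime model is computable, while every copy of every other countable model computes $0^{(n)}$.*

The following is immediate. Part (2) is the analogue of the theorem of [ALS].

**Corollary.**

1. *An uncountably categorical $T$ has an arithmetical model iff all its countable models have arithmetical copies, iff for some $c$ we have $T\cap B_k\le_T0^{(k+c)}$ uniformly in $k$.*
2. *A degree computes a copy of every countable model of every uncountably categorical theory with a computable model iff it computes every arithmetical set.*

**Method and credit.** In [GHK], workers use the symmetric back-and-forth relations, and each worker modifies a request before passing it down. A worker then needs only the relations near its own level. Section 2 carries this idea to infinitely many levels. Infinite worker constructions go back to Harrington and Knight (see [Kn]), and the game formulation is modelled on Montalbán's [Mo].

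From [AK] we take the coding of $B_k$-types by formulas of least rank, and the division into cases by bounded saturation. Going beyond strong minimality requires two further results. Morley rank can be computed with a bounded number of extra jumps, however many variables there are (Lemma 3.3). Formulas of bounded complexity control which permutations of a strongly minimal set extend to automorphisms (Theorem 5.3).

## 2. Infinitely many workers

Tuples are finite and may have repetitions. We view a tuple $\bar a$ as a function on $|\bar a|=\{0,\dots,|\bar a|-1\}$.

A *tower* on a countably infinite relational structure is a sequence of equivalence relations $\equiv_k$ ($k<\omega$) between tuples of equal length such that:

* **(T1)** $\equiv_0$-equivalent tuples satisfy the same atomic formulas;
* **(T2)** $\bar a\equiv_k\bar b$ implies $\bar a\circ f\equiv_k\bar b\circ f$ for every injection $f:m\to|\bar a|$;
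* **(T3)** if $\bar a\equiv_{k+1}\bar b$, then for every $\bar c$ there is $\bar d$ with $\bar a\bar c\equiv_k\bar b\bar d$.

It follows that $\equiv_{k+1}$ refines $\equiv_k$, and that

$$\bar a\circ f\equiv_{k+1}\bar b\ \Longrightarrow\ \text{there is }\bar a'\equiv_k\bar a\text{ with }\bar a'\circ f=\bar b.\tag{1}$$

A *$k$-label* is an $\equiv_k$-class $p=[\bar a]_k$, and its length is $|p|=|\bar a|$. Put $f^*[\bar a]_k=[\bar a\circ f]_k$. Write $p\sqsubseteq q$ if $p=[\bar a]_j$ and $q=[\bar a\bar b]_k$ for some $\bar a,\bar b$ and $j\le k$.

A $k$-label $q$ *answers* a $(k+1)$-label $u$ if $u=[\bar a]_{k+1}$ and $q=[\bar a\bar b]_k$ for some $\bar a,\bar b$. By (T3), every tuple in $u$ then extends to a tuple in $q$.

The tower is *$X$-effective* if labels have unique numerical codes such that:

* uniformly in $k$, the oracle $X^{(k)}$ recognizes the codes of $k$-labels, and computes from $[\bar a]_k$ its length and all labels $[\bar a\circ f]_j$ with $j\le k$;
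* $X$ decides which atomic formulas hold in a given $0$-label.

Two players, Builder and Opponent, play the game $G_\omega$. In round $k$, Builder plays a $(k+1)$-label $u_k$, called a *request*, with $q_{k-1}\sqsubseteq u_k$ if $k>0$. Opponent plays a $k$-label $q_k$ answering it. Thus $q_0\sqsubseteq q_1\sqsubseteq\cdots$.

If the lengths tend to infinity, these labels decide all atomic formulas in the variables $x_0,x_1,\dots$. The resulting structure on the variables, modulo equality, is the *outcome*. A strategy $\Lambda$ for Builder is *$X$-effective* if $X^{(k+1)}$ uniformly computes $u_k=\Lambda(q_0,\dots,q_{k-1})$.

**Theorem 2.1.** *Given an $X$-effective tower and an $X$-effective strategy $\Lambda$, some play following $\Lambda$ has lengths tending to infinity and an outcome with an $X''$-computable copy.*

*Proof.* Let $G_k$ be the game with the same rules, except that all requests are $(k+1)$-labels and all answers are $k$-labels. We identify a position with its sequence of answers.

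For each position $h$ of length $k$ following $\Lambda$, we define a strategy $\Sigma_h$ for Builder in $G_k$. We call it a worker. It uses the oracle $X^{(k+2)}$ and an index $e$ of a Turing functional. The procedure will halt and make legal moves for every $e$. By the recursion theorem, we may therefore assume that $\Sigma_h=\Phi_e^{X^{(|h|+2)}}(h,\cdot)$ for all $h$.

**The workers.** In round $0$, the worker plays $\Lambda(h)$ and receives an answer $q_0$. Put $h'=h^\frown q_0$. From now on the worker simulates $\Sigma_{h'}$.

After each round $s\ge1$ it holds a *record*. This consists of a finite legal play $w_0,r_0,\dots,w_m,r_m$ of $G_{k+1}$ and maps $f_0\subseteq\dots\subseteq f_m$, where $f_i$ is a permutation of $|r_i|$, such that

$$|r_m|=|q_s|\quad\text{and}\quad f_m^*q_s\sqsubseteq r_m .$$

In round $s\geq 1$ it chooses an *index* $i$, a $(k+2)$-label $w$, its request $u_s$, and an injection $g:|w|\to|u_s|$ satisfying

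$$q_{s-1}\sqsubseteq u_s\quad\text{and}\quad g^*u_s\sqsubseteq w.\tag{2}$$

*Round 1.* Take $i=0$ and $w=\Lambda(h')$, which $X^{(k+2)}$ computes. Let $g$ be the identity, and let $u_1\sqsubseteq w$ be the $(k+1)$-label of length $|w|$.

*Round $s\ge2$.* For $1\le j\le m+1$, guess $\Sigma_{h'}(r_0,\dots,r_{j-1})$ by running $\Phi_e$ for $s$ steps with the stage-$s$ approximation to $X^{(k+3)}$. If this does not return a $(k+2)$-label $\sqsupseteq r_{j-1}$, use the least such label as the guess. Let $i$ be the least $j\in[1,m]$ whose guess differs from $w_j$, or $m+1$ if there is none. Let $w$ be the guess at $i$.

The worker now modifies the request $w$ so that it respects $q_{s-1}$. Put $n=|r_{i-1}|$ and $\ell=|q_{s-1}|$. Extend $f_{i-1}$ to $g$ by setting $g(n+t)=\ell+t$ for $t<|w|-n$. Search for $u_s$ satisfying (2).

Such a $u_s$ exists. Choose $\bar a$ with $r_m=[\bar a\circ f_m]_{k+1}$, so that $q_{s-1}=[\bar a]_k$. Write $w=[\bar b\bar c]_{k+2}$ with $|\bar b|=n$. Both $\bar a\circ f_{i-1}$ and $\bar b$ have $(k+1)$-label $r_{i-1}$. By (1), some $\bar a'\equiv_k\bar a$ has $\bar a'\circ f_{i-1}=\bar b$. Then $u_s=[\bar a'\bar c]_{k+1}$ satisfies (2).

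*Updating the record.* When the answer $q_s$ arrives, extend $g$ to a permutation $f$ of $|q_s|$. Search for a $(k+1)$-label $r$ of length $|q_s|$ that answers $w$ and has $f^*q_s\sqsubseteq r$.

Such an $r$ exists. Write $q_s=[\bar d]_k$, where an initial segment of $\bar d$ has label $u_s$, and write $w=[\bar b]_{k+2}$. By (2), $\bar d\circ g\equiv_{k+1}\bar b$. By (T3), $\bar b$ extends to some $\bar b'\equiv_k\bar d\circ f$. Take $r=[\bar b']_{k+1}$.

Keep the entries of the record below $i$, discard the others, and put $(w_i,r_i,f_i)=(w,r,f)$. All searches involve only labels of level at most $k+2$. This completes the definition of $\Sigma_h$.

**Lifting a play.** Let $(q_s)$ be an infinite play following $\Sigma_h$. We claim that each index $i$ is used in a last round $s_i$, and that the final entries $w_i,r_i$ form a play following $\Sigma_{h'}$.

Index $0$ is used only in round $s_0=1$. Assume the claim below $i$. Index $i$ is used in round $s_{i-1}+1$. The guesses at the now fixed position $(r_0,\dots,r_{i-1})$ converge to the true move of $\Sigma_{h'}$. After they converge, index $i$ is used at most once more, and $w_i$ is that move. This proves the claim.

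The final entries satisfy

$$s_i\ge i+1,\qquad |r_i|=|q_{s_i}|,\qquad f_i^*q_{s_i}\sqsubseteq r_i .\tag{3}$$

Moreover, $\bigcup_i f_i$ is a permutation of $\omega$ that fixes every number below $|q_0|$.

**The diagonal play.** Let $(q^0_s)_s$ be an $X''$-computable play following $\Sigma_\emptyset$ in which every answer is longer than its request. Its outcome has an $X''$-computable copy. Repeated lifting gives plays $(q^k_s)_s$ of $G_k$, together with permutations $\pi_k=\bigcup_if_i$ relating play $k+1$ to play $k$. The first answers $(q^k_0)_k$ form a play of $G_\omega$ following $\Lambda$.

Let $\rho_k=\pi_0\circ\dots\circ\pi_{k-1}$. By (3) and induction on $k$:

* $|q^k_s|\ge k+s$, and $\rho_k$ restricts to a permutation of $|q^k_s|$;
* the map $x_j\mapsto x_{\rho_k(j)}$ carries the atomic diagram of play $k$ to that of play $0$.

Also, $\rho_{k+1}$ agrees with $\rho_k$ below $|q^k_0|$. So the maps $\rho_k{\restriction}|q^k_0|$ combine into a permutation of $\omega$. It induces an isomorphism from the outcome of $(q^k_0)_k$ to the outcome of $(q^0_s)_s$. ∎

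## 3. Computing ranks and types

In Sections 3–6, fix $T$ and $Z$ as in Theorem A. We may assume that the language is relational.

A *constant* is a number depending only on $T$. A family $(R_k)$ of sets or functions is *graded* if $Z^{(k+c)}$ computes $R_k$ uniformly in $k$, for some constant $c$. Gradedness is preserved by fixed arithmetical definitions and by constant shifts of $k$.

We use basic stability theory and the following standard facts [BL, B, P].

* $T$ is $\omega$-stable. It has a countable saturated model $\mathcal C$. Over each set it has a prime model, which is atomic over that set. Definable groups satisfy the descending chain condition on definable subgroups.
* Morley rank is finite and additive: $\mathrm{RM}(\bar a\bar b/A)=\mathrm{RM}(\bar a/A\bar b)+\mathrm{RM}(\bar b/A)$.
* There is a strongly minimal formula $D$ whose parameters realize an isolated type. Once these parameters are named, every proper elementary extension of a model enlarges $D$. The countable models are classified by the dimension of $D$, and $\mathcal C$ is the one of infinite dimension.

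Name the parameters of $D$ by unary predicates. Every model of the old theory expands to a model of the new one. Since their type is isolated, $T\cap B_k$ remains graded. We work in a monster model $\mathbb M\succ\mathcal C$, and put $\mathrm{RM}(\emptyset)=-1$.

**Lemma 3.1.** *There is a formula $\chi(x,y,\bar z)$ such that:*

* *the sets $\chi(a,\mathbb M,\bar c)$ are subsets of $D$ of bounded finite size;*
* *whenever $M\prec\mathbb M$ and $a\notin M$, there are $\bar c\in M$ and $d\notin M$ with $\chi(a,d,\bar c)$.*

*Proof.* Given $M$ and $a$, the prime model over $Ma$ contains some $d\in D\setminus M$. A formula isolating $\mathrm{tp}(d/Ma)$ has no solution in the infinite set $D(M)$, so it is algebraic. Hence some formula with the first property works for this $M$ and $a$, and its witness $d$ lies in every model containing $Ma$.

Apply compactness to the theory of elementary pairs $M\prec M'$ with a distinguished element of $M'\setminus M$. Finitely many such formulas suffice. Take their disjunction. ∎

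Fix $k_0$ with $D,\chi\in B_{k_0}$. For a nonempty definable set $S$ of tuples, put $S_{i,\bar c,d}=\{\bar a\in S:\chi(a_i,d,\bar c)\}$.

**Lemma 3.2.**

(a) *For fixed $i$ and $\bar c$, only finitely many $d$ satisfy $\mathrm{RM}(S_{i,\bar c,d})=\mathrm{RM}(S)$.*

(b) *$\mathrm{RM}(S)\ge m+1$ iff, for some $i$ and $\bar c$, infinitely many $d$ satisfy $\mathrm{RM}(S_{i,\bar c,d})\ge m$.*

*Proof.* The set $S$ lies in finitely many global types of rank $\mathrm{RM}(S)$. Each contains $\chi(x_i,d,\bar c)$ for only finitely many $d$. This proves (a), and hence the right-to-left direction of (b).

For the other direction, let $S$ be defined over a model $M$. Take $\bar a\in S$ with $\mathrm{RM}(\bar a/M)\ge m+1$. Some $a_i$ is outside $M$; take $\bar c$ and $d$ for it from Lemma 3.1. Since $d\in\mathrm{acl}(M\bar a)$ and $\mathrm{RM}(d/M)=1$, additivity gives $\mathrm{RM}(\bar a/Md)\ge m$. The infinitely many conjugates of $d$ over $M$ are as required. ∎

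**Lemma 3.3.** *The Morley rank of $B_k$-formulas, in any number of variables, is graded.*

*Proof.* Assume $k\ge k_0$. For $\varphi(\bar x;\bar w)\in B_k$ and $b\ge1$, define

$$\Theta^b_0[\varphi]=\exists\bar x\,\varphi,\qquad \Theta^b_{m+1}[\varphi]=\bigvee_{i<|\bar x|}\exists\bar z\,\exists^{\ge b}y\ \Theta^b_m[\varphi\wedge\chi(x_i,y,\bar z)],$$

where $y,\bar z$ are fresh parameter variables. These formulas are built from $B_k$-formulas using only $\wedge$, $\vee$ and $\exists$. So they are effectively equivalent to $B_{k+1}$-formulas, whatever $m$ is.

We claim that, for all sufficiently large $b$, the formula $\Theta^b_m[\varphi]$ defines $\{\bar w:\mathrm{RM}(\varphi(\bar x;\bar w))\ge m\}$. This follows by induction on $m$ from Lemma 3.2(b), because the finite members of a definable family of subsets of $D$ have bounded size.

Thus, for $\varphi$ without parameters, $\mathrm{RM}(\varphi)\ge m$ iff $\Theta_m^b[\varphi]\in T$ for almost all $b$. This condition is $\Sigma^0_2$ in $T\cap B_{k+1}$. ∎

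The *$B_k$-type* of a tuple is the set of $B_k$-formulas it satisfies. Write $\bar a\equiv_k\bar b$ when the $B_k$-types agree. By saturation, these relations form a tower on $\mathcal C$, the *tower of types*. We identify its labels with $B_k$-types, so that $\sqsubseteq$ becomes inclusion. The rank of a $B_k$-type is the least rank of its formulas.

If $\theta$ has least Morley rank and degree in a $B_k$-type $p$, then

$$p=\{\varphi\in B_k:\mathrm{RM}(\theta\wedge\neg\varphi)<\mathrm{RM}(\theta)\}.\tag{4}$$

Code $p$ by its length and the least $\theta\in B_k$ satisfying (4). By Lemma 3.3, the set of codes, the relation $\varphi\in p$, and the function $\mathrm{RM}(p)$ are graded. Hence the tower of types is $Z^{(c)}$-effective for a constant $c$.

By Theorem 2.1, **every graded strategy on this tower has an outcome with a $Z^{(c)}$-computable copy, for some constant $c$.**

## 4. Models that are saturated at every bounded level

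Call $N\models T$ *$k$-saturated* if it realizes every consistent set of $B_k$-formulas in finitely many variables over a finite subset of $N$.

Let $\mathfrak g_n$ be the complete type of $n$ independent elements of $D$. We have $\varphi\in\mathfrak g_n$ iff $\varphi\wedge\bigwedge_{i<n}D(x_i)$ has rank $n$. So $\mathfrak g_n\cap B_k$ is graded, uniformly in $n$.

A $B_j$-type $p$ *allows* a tuple $\bar y$ of its variables if $p\cup\mathfrak g_{|\bar y|}(\bar y)$ is consistent. By (1), this holds iff $p$ extends to a $B_{j+1}$-type containing $\mathfrak g_{|\bar y|}(\bar y)\cap B_{j+1}$. So allowing is graded. Every realization of a request extends to a realization of any answer to it. Therefore:

$$\text{if $u$ allows $\bar y$ and $q$ answers $u$, then $u\cup q\cup\mathfrak g_{|\bar y|}(\bar y)$ is consistent.}\tag{5}$$

List effectively all formulas of the form $\exists y\,\varphi(\bar x,y)$. A request $u_{k+1}$ *supplies witnesses* if, for each of the first $k$ listed formulas that belongs to $q_k$, it contains $\varphi(\bar x,x_j)$ for some $j$.

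Suppose all requests $u_{k+1}$ supply witnesses and the lengths tend to infinity. Then $t=\bigcup_kq_k$ is a complete type in $x_0,x_1,\dots$. By the Tarski–Vaught test, the outcome is a model of $T$ enumerated by a realization of $t$.

**Proposition 4.1.** *$\mathcal C$ has a $Z^{(c)}$-computable copy for a constant $c$.*

*Proof.* Builder starts with the type of the empty tuple. Suppose $u_k$ allows the variables $y_1,\dots,y_k$ chosen so far. Builder plays the least request $u_{k+1}$ that is longer than $q_k$, supplies witnesses, and allows $y_1,\dots,y_{k+1}$, where $y_{k+1}$ is its last variable. Such a request exists by (5).

This strategy is graded. Every outcome is a model in which $y_1,y_2,\dots$ are independent elements of $D$, so it is isomorphic to $\mathcal C$. ∎

**Proposition 4.2.** *There is a constant $c$ such that every finite-dimensional model $N$ that is $k$-saturated for all $k$ has a $Z^{(c)}$-computable copy.*

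*Proof.* Assume $N\prec\mathcal C$. Let $\bar g$ be a basis of $D(N)$, of length $n$, and put $\bar y=(x_0,\dots,x_{n-1})$. Builder starts with $\mathfrak g_n\cap B_1$, and all its requests will allow $\bar y$.

A *candidate at $k$* is a $B_{k+2}$-type $w\supseteq q_k$ of length $|q_k|$ that allows $\bar y$. Candidates exist by (5). Write $w{\restriction}i$ for the restriction to the first $i$ variables, and put

$$\alpha_i(w)=\mathrm{RM}\big((w{\restriction}i)\cap B_{k+1}\big),\qquad\beta_i(w)=\mathrm{RM}(w{\restriction}i).$$

Builder chooses a candidate $w_k$ for which $(\alpha_1,\beta_1,\alpha_2,\beta_2,\dots)$ is lexicographically least. It then plays a request $u_{k+1}\supseteq w_k$ that allows $\bar y$ and supplies witnesses. Ties are broken by least code. This strategy is graded uniformly in $n$. It remains to show that every outcome is isomorphic to $N$. Let $t=\bigcup q_k$.

*Claim. For each $i$ and all sufficiently large $k$, every candidate $w$ at $k$ has $w{\restriction}i\subseteq t$.*

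This is trivial for $i=0$. Assume it for $i-1$. For large $k$, all candidates then agree on the entries before $\alpha_i$.

Choose $\theta\in t{\restriction}i$ of least rank and degree, and let $R$ be its rank. For large $k$ we have $\theta\in q_k$. A $B_j$-type in $i$ variables that contains $\theta$ has rank $R$ if it is contained in $t$, and has smaller rank otherwise. In particular, $\alpha_i,\beta_i\le R$ for all candidates.

Since $w_k\cap B_{k+1}\subseteq q_{k+1}\subseteq t$, we have $\alpha_i(w_k)=R$. By minimality, for all large $k$, every candidate has $\alpha_i=R$.

By (5), some candidate $w'$ at $k+1$ contains $w_k$. Hence $\beta_i(w_k)=\alpha_i(w')=R$. By minimality again, every candidate at $k$ has $\beta_i=R$. This proves the claim.

Now fix $i\ge n$. Choose $k$ such that $|q_k|\ge i$ and the claim holds from $k$ on. Since $t{\restriction}n=\mathrm{tp}(\bar g)$ and $N$ is $(k+1)$-saturated, some $\bar a\in N$ extending $\bar g$ realizes $(t{\restriction}i)\cap B_{k+1}$.

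Suppose $\bar a$ realizes $(t{\restriction}i)\cap B_{j+1}$, where $j\ge k$. By (T3), it extends in $\mathcal C$ to a realization of $q_j$. The $B_{j+2}$-type of that realization is a candidate at $j$. By the claim, $\bar a$ realizes $(t{\restriction}i)\cap B_{j+2}$. By induction, $\bar a$ realizes $t{\restriction}i$.

Since $D(N)\subseteq\mathrm{acl}(\bar g)$, every element of $D$ in the outcome is therefore algebraic over the independent tuple $\bar y$. The outcome has dimension $n$, so it is isomorphic to $N$. ∎

## 5. Extending permutations of the strongly minimal set

This section is pure model theory. The first lemma is Shelah's definability of types, with the quantifiers counted. It holds in every stable theory.

**Lemma 5.1.** *Let $\psi(\bar x,\bar y)\in B_k$, let $\bar a$ be a tuple, and let $A$ be any set. There are $\delta\in B_{k+1}$ and $\bar d\in A$ such that $\psi(\bar a,\bar b)\leftrightarrow\delta(\bar b,\bar d)$ for all $\bar b\in A$.*

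*Proof.* Write $R(\theta)\ge m$ if there are tuples $\bar b_\nu$ ($\nu\in2^{<m}$) and solutions $\bar a_\eta$ of $\theta$ ($\eta\in2^m$) such that $\psi(\bar a_\eta,\bar b_{\eta\restriction i})$ holds iff $\eta(i)=1$. By stability, $R$ is finite.

Among the finite conjunctions of instances of $\psi$ and $\neg\psi$ over $A$ that hold of $\bar a$, choose $\theta$ with $m=R(\theta)$ least. For $\bar b\in A$, the two formulas $\theta\wedge\psi(\bar x,\bar b)$ and $\theta\wedge\neg\psi(\bar x,\bar b)$ cannot both have $R\ge m$. The one satisfied by $\bar a$ does. So $\psi(\bar a,\bar b)$ holds iff $R(\theta\wedge\psi(\bar x,\bar b))\ge m$, which is a $B_{k+1}$ condition. ∎

A definable set in $\mathbb M^{eq}$ is *internal* if it is the image of a definable subset of some $D^l$ under a definable function, with parameters allowed. A *ladder* on a definable set $S$ is a chain of definable equivalence relations $E_0\supseteq\dots\supseteq E_r$ on $S$ such that $E_0$ has one class, $E_r$ is equality, and $S'/E_{i+1}$ is internal for every $E_i$-class $S'$.

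The next lemma is a form of Zilber's ladder theorem [Z].

**Lemma 5.2.** *Every nonempty $S\subseteq\mathbb M$ definable over $e\in\mathbb M^{eq}$ has an $e$-definable ladder.*

*Proof.* We use induction on Morley rank and degree. Finite sets are internal, so assume that $S$ is infinite.

Take a model $M$ with $e\in M^{eq}$, and $a\in S$ with $\mathrm{RM}(a/M)=\mathrm{RM}(S)$. Take $\bar c$ and $d$ from Lemma 3.1. Let $s_1,\dots,s_m$ be the global nonforking extensions of $\mathrm{tp}(\bar c/e)$. For $x,x'\in S$, put $xEx'$ if every $s_j(\bar z)$ contains

$$\forall y\,\big(\chi(x,y,\bar z)\leftrightarrow\chi(x',y,\bar z)\big).$$

By definability of types, $E$ is an $e$-definable equivalence relation.

By stability, whether an instance of this formula belongs to $s_j$ is decided by majority vote on a fixed, sufficiently long finite Morley sequence of $s_j$. So there is a finite set $C$ of tuples such that the finite sets $\chi(x,\mathbb M,\bar c')\subseteq D$, for $\bar c'\in C$, determine the $E$-class of $x$. Thus $S/E\subseteq\mathrm{dcl}(D,C,e)$. By compactness, $S/E$ is internal.

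Let $p$ be the global nonforking extension of $\mathrm{tp}(a/M)$. Suppose an $E$-class belongs to $p$. That class is $M$-definable, so it contains $a$ and any $a'\models p|Ma$. Since $\bar c$ is independent from $aa'$ over $e$, it realizes some $s_j$ over $eaa'$. Therefore $\chi(a',d,\bar c)$ holds, and $d\in\mathrm{acl}(Ma)\cap\mathrm{acl}(Ma')=M$. This is a contradiction.

So every $E$-class has smaller rank than $S$, or the same rank and smaller degree. By induction, each class has a ladder definable over $e$ and the code of the class. By compactness, finitely many formulas suffice to define all these ladders and to witness internality. Pad the ladders to a common length and combine them by cases below $E$. ∎

A map $\sigma$ is *$k$-elementary over $\bar a$* if $\varphi(\bar a,\bar b)\leftrightarrow\varphi(\bar a,\sigma\bar b)$ for all $\varphi\in B_k$ and all tuples $\bar b$ from its domain.

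**Theorem 5.3.** *There is a constant $K\ge k_0$ such that, for every tuple $\bar a\in\mathcal C$, every permutation of $D(\mathcal C)$ that is $K$-elementary over $\bar a$ extends to an automorphism of $\mathcal C$ fixing $\bar a$.*

*Proof.* Fix a $\emptyset$-definable ladder $E_0,\dots,E_r$ on the universe. Pass to the many-sorted structure with sorts $D$ and $V_i=\mathcal C/E_i$, where $V_r=\mathcal C$. Add the graphs of the inclusion $D\to V_r$ and of the projections $V_{i+1}\to V_i$. Translating formulas back to the original language raises their level by at most a constant. So we may measure levels in the new language.

Put $Y_i=D\sqcup V_0\sqcup\dots\sqcup V_i$. For $i<r$ and $e\in V_i$, let $F_e\subseteq V_{i+1}$ be the fibre over $e$.

**Charts.** A *chart* for $F_e$ is a pair $(h,\bar c)$ such that:

* $h(\bar y,\bar z)$ is a $\emptyset$-definable partial function, with $\bar y$ ranging over sorts of $Y_i$;
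* $\bar c\in F_e$, and $h(\cdot,\bar c)$ has range $F_e$.

Every fibre in the monster model has a chart. Indeed, by Lemma 5.1, the graph of a function witnessing internality is definable over $D\cup F_e\cup\{e\}$. Treat the parameters from $D\cup\{e\}$ as further arguments. Take $\bar c$ nonempty, and restrict the values of $h$ to the fibre containing $z_0$.

That a given $h$ yields a chart for $F_e$ is a first-order property of $e$. By compactness, finitely many functions $h$ suffice for all fibres. Fix $k_1$ such that their graphs are in $B_{k_1}$.

*Claim. Let $i<r$ and $k\ge k_1$. Every sort-preserving permutation $\sigma$ of $Y_i$ that is $(k+4)$-elementary over $\bar a$ extends to one of $Y_{i+1}$ that is $k$-elementary over $\bar a$.*

The theorem follows by applying the claim $r$ times. Here we use that $V_0$ is a point, and that a permutation of $Y_r$ that is $0$-elementary over $\bar a$ is an automorphism fixing $\bar a$.

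To prove the claim, enumerate $V_i$ as $e_0,e_1,\dots$, with repetitions if it is finite. Choose charts $(h_j,\bar c_j)$ for the fibres $F_{e_j}$. Put

$$W_n=\bigcup_{j\le n}F_{e_j},\qquad W'_n=\bigcup_{j\le n}F_{\sigma e_j}.$$

Let $\Delta_0\subseteq\Delta_1\subseteq\cdots$ be finite sets exhausting the $B_k$-formulas over $\bar a$ with free variables in the sorts of $Y_{i+1}$. Let $\Delta_0$ contain equality, the projection $V_{i+1}\to V_i$, and the graphs of the finitely many functions $h_j$.

Let $I_n$ be the set of bijections $\tau:W_n\to W_n'$ such that $\sigma\cup\tau$ preserves the truth values of all formulas in $\Delta_n$. Restriction maps $I_m$ into $I_n$ for $m\ge n$. It suffices to find a compatible sequence $\tau_n\in I_n$.

**Each $I_n$ is nonempty.** Put $\bar c=\bar c_0\dots\bar c_n$. In each formula of $\Delta_n$, replace the free variables of sort $V_{i+1}$ by expressions $h_j(\bar y,\bar z_j)$ with $j\le n$, in all possible ways. Use fresh variables $\bar y$ for each variable replaced, and require the values to be defined. This gives finitely many $B_{k+1}$-formulas $\psi(\bar a,\bar z,\bar y)$.

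By Lemma 5.1, each $\psi(\bar a,\bar c,\bar y)$ is equivalent to a $B_{k+2}$-formula $\delta_\psi(\bar y,\bar d)$ with $\bar d\in Y_i$. So the following statement is true:

$$\exists\bar z\,\Big[\bigwedge_{j\le n}\operatorname{ran}h_j(\cdot,\bar z_j)=F_{e_j}\ \wedge\ \bigwedge_\psi\forall\bar y\,\big(\psi(\bar a,\bar z,\bar y)\leftrightarrow\delta_\psi(\bar y,\bar d)\big)\Big].$$

It is $B_{k+4}$, so it stays true when $\sigma$ is applied to $\bar d$ and the $e_j$. Let $\bar c'$ witness the resulting statement. Since $\sigma$ preserves each $\delta_\psi$, we get $\psi(\bar a,\bar c,\bar y)\leftrightarrow\psi(\bar a,\bar c',\sigma\bar y)$ for all $\bar y$. Define

$$\tau\big(h_j(\bar y,\bar c_j)\big)=h_j(\sigma\bar y,\bar c'_j).$$

The formulas $\psi$ that come from equality show that $\tau$ is well defined and injective. The range conditions show that it is onto $W_n'$. The remaining $\psi$ show that $\tau\in I_n$.

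**There is a compatible sequence.** Let $H_n$ be the group of permutations $g$ of $W_n$ such that $\mathrm{id}_{Y_i}\cup g$ preserves the truth values of $\Delta_n$. Then $I_n=\tau H_n$ for any $\tau\in I_n$.

Each $g\in H_n$ satisfies $g(h_j(\bar y,\bar c_j))=h_j(\bar y,g\bar c_j)$, so it is uniformly definable from the tuple $g\bar c$. Since $\Delta_n$ is finite, the set of tuples that arise in this way is definable. Thus $H_n$ is a definable group, and the restriction maps $H_m\to H_n$ are definable homomorphisms.

Fix $n$. By the descending chain condition, the images of the groups $H_m$ in $H_n$ are eventually constant. The images of the sets $I_m$ in $I_n$ are nested cosets of those images. So they too are eventually constant, with a nonempty value $J_n$. Restriction maps $J_{n+1}$ onto $J_n$, so we can choose the $\tau_n\in J_n$ successively. ∎

## 6. The remaining models

Let $\mathrm{acl}_k(\bar b)$ be the union of the finite sets defined by $B_k$-formulas over $\bar b$.

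**Lemma 6.1.** *If $k\ge k_0$ and $N$ is not $k$-saturated, then $D(N)\subseteq\mathrm{acl}_{k+1}(\bar b)$ for some $\bar b\in N$.*

*Proof.* Suppose there is no such $\bar b$. Consider the consistent sets of $B_k$-formulas over finite subsets of $N$ that are closed under conjunction and omitted in $N$. Choose one, $q(\bar x)$, of least rank $m$. Let $\theta\in q$ have rank $m$.

A realization $\bar a$ of $q$ has some $a_i\notin N$. Lemma 3.1 gives $\bar c\in N$ and $d\notin N$ with $\chi(a_i,d,\bar c)$. By Lemma 3.2(a), only finitely many $d'\in N$ give $\theta\wedge\chi(x_i,d',\bar c)$ rank $m$. Let $\bar b\in N$ contain these elements, the tuple $\bar c$, and the parameters of $q$. Choose $d^*\in D(N)\setminus\mathrm{acl}_{k+1}(\bar b)$.

For $\varphi\in q$, the $B_{k+1}$-formula $\exists\bar x\,(\varphi\wedge\chi(x_i,y,\bar c))$ holds of $d\notin N$. So it defines a cofinite subset of $D$, and it holds of $d^*$. Hence $q\cup\{\chi(x_i,d^*,\bar c)\}$ is consistent. It is omitted in $N$ and has rank less than $m$, a contradiction. ∎

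By Proposition 4.1, we may identify $\mathcal C$ with a copy in which satisfaction of $B_k$-formulas is graded.

**Lemma 6.2.** *There is a constant $c$ with the following property. If $N\prec\mathcal C$ is finite-dimensional and not $k$-saturated, where $k\ge k_0$, then $Z^{(k+c)}$ computes the domain of some $A\prec\mathcal C$ isomorphic to $N$.*

*Proof.* Put $D_0=D(N)$. By Lemma 6.1, $D_0=D(\mathcal C)\cap\mathrm{acl}_{k+1}(\bar b)$ for some $\bar b$. So $Z^{(k+c_1)}$ computes $D_0$, for a constant $c_1$.

Call $\bar a\in\mathcal C$ *good* if for every $\psi\in B_K$ there are $\delta\in B_{K+1}$ and $\bar d\in D_0$ such that

$$\mathcal C\models\forall\bar y\in D\ \big(\psi(\bar a,\bar y)\leftrightarrow\delta(\bar y,\bar d)\big).$$

Since $K$ is a constant, $Z^{(k+c)}$ decides goodness for a constant $c$. We need two facts.

(i) *If $P\prec\mathcal C$ and $D(P)=D_0$, then every tuple from $P$ is good.* Apply Lemma 5.1 to the set $D_0$, and use $P\prec\mathcal C$. In particular, the empty tuple is good.

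(ii) *If $\bar a$ is good, then $D\cap\mathrm{acl}(D_0\bar a)=D_0$.* Let $d,d'\in D(\mathcal C)\setminus D_0$. Extending each to a basis over $D_0$ gives an elementary permutation $\sigma$ of $D(\mathcal C)$ that fixes $D_0$ pointwise and sends $d$ to $d'$. By goodness, $\sigma$ is $K$-elementary over $\bar a$. By Theorem 5.3, it extends to an automorphism fixing $\bar a$. So $d$ has infinitely many conjugates over $D_0\bar a$.

Go through the elements of $\mathcal C$ in order. Put an element into $A$ exactly when it forms a good tuple together with the elements already chosen. Then $A\le_TZ^{(k+c)}$. By (ii), $D\cap\mathrm{acl}(D_0\cup A)=D_0$.

Let $P\prec\mathcal C$ be prime over $D_0\cup A$. Suppose $d\in D(P)\setminus D_0$. A formula isolating its type over $D_0\cup A$ has no solution in the infinite set $D_0$, so it is algebraic. This is impossible. Thus $D(P)=D_0$.

By (i), no element of $P$ was rejected, so $A=P$. It has the same dimension as $N$, and hence $A\cong N$. ∎

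The number $k$ depends on $N$. A second application of Theorem 2.1 removes this dependence.

**Proof of Theorem A.** By Propositions 4.1 and 4.2, it remains to treat a finite-dimensional $N\prec\mathcal C$ that is not $k$-saturated for some $k\ge k_0$. Take the least such $k$, and take $A$ from Lemma 6.2. If $k=k_0$, we are done.

Otherwise, $A$ is $(k-1)$-saturated. Define relations on tuples from $A$ as follows. For $j<k$, let $\equiv_j$ be equality of $B_j$-types. For $j\ge k$, let $\equiv_j$ be equality of tuples. This is a tower: (T3) follows from $(k-1)$-saturation when $j+1<k$, and is trivial otherwise.

For $j<k$, all $B_j$-types are realized in $A$, and we use the codes of Section 3. For $j\ge k$, a label is coded by its one tuple. For a suitable constant $c$, the oracle $Z^{(k+c)}$ decides $A$ and finds the code of the $B_i$-type of any tuple, for $i<k$. So the tower is $Z^{(c)}$-effective, with $c$ independent of $N$ and $k$.

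While $j+1<k$, Builder plays the least legal request in round $j$. After that, it plays the least tuple that is a legal request and contains the first $j$ elements of $A$. This strategy is $Z^{(c)}$-effective, and all its outcomes are isomorphic to $A$. Theorem 2.1 gives a $Z^{(c+2)}$-computable copy of $N$.

Let $n$ be the largest of the constants obtained in the four cases. ∎

## 7. Proof of Theorem B

We code $0^{(n)}$ into the quantifier-free type of a generic point of $D^r$. We then hide the coordinates by Marker extensions.

**Step 1: a point of finite rank.** There is a $\Pi^0_1$ class $Q_n\subseteq2^\omega$ of finite Cantor–Bendixson rank with a member computing $0^{(n)}$. This is known [CCSSW], and here is a short proof.

For $A\subseteq\omega$, let $a_0,a_1,\dots$ be a uniformly $A$-computable injective enumeration of $A'$. Put

$$H_t=\{s\le t: a_s<a_u\text{ whenever }s<u\le t\}.$$

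The sets $H_t$ converge pointwise to the infinite set $H$ of true stages, and $A\oplus H$ computes $A'$. The class

$$Q^A=\{Y:\ Y\cap[0,t]=H_t\text{ for all }t\in Y\}=\{\emptyset,H\}\cup\{H_t:t\in\omega\}$$

is uniformly $\Pi^0_1(A)$ and has only one limit point.

Put $Q_0=\{\emptyset\}$ and $Q_{n+1}=\{A\oplus Y:A\in Q_n,\ Y\in Q^A\}$. If the $m$th derivative of $Q_n$ is empty, then so is the $2m$th derivative of $Q_{n+1}$. By induction, $Q_n$ is as required.

Intersecting with a clopen set, we obtain a computable tree $U\subseteq2^{<\omega}$ such that $[U]$ has finite rank and has a unique point $G$ of maximal rank, with $G\ge_T0^{(n)}$.

**Step 2: coordinates.** Give $\hat U=U\cup[U]$ the compact topology generated by the cones $\{\tau:\sigma\subseteq\tau\}$, for $\sigma\in 2^{<\omega}$, and their complements. Its isolated points are the nodes of $U$. So $G$ is its unique point of maximal rank $r$, where $1\le r<\omega$.

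By the Mazurkiewicz–Sierpiński theorem, a countable compact Hausdorff space is determined by its Cantor–Bendixson rank and degree. Hence $\hat U$ is homeomorphic to the Cartesian power $(\omega+1)^r$, with $G$ corresponding to $(\omega,\dots,\omega)$.

In both spaces, the rank and degree of a clopen set are arithmetical functions of its code, because ranks are bounded by $r$. A back-and-forth construction matching these invariants therefore gives an arithmetical isomorphism of the clopen algebras. On atoms, it induces an arithmetical bijection $\beta:U\to D^r$, where $D=\omega$.

Let $P_\sigma=\{\tau\in U:\sigma\subseteq\tau\}$. The set $\beta(P_\sigma)$ is the trace of a clopen subset of $(\omega+1)^r$. So it is defined by a Boolean combination of equations $x_j=m$ with $m\in\omega$. When all those equations are false, the combination is true iff $\sigma\subset G$.

Let $\mathcal A$ have sorts $D$ and $U$, a name for each element of $D$, the predicates $P_\sigma$, and the graph of $\beta$. It has the following property:

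> $(\dagger)$ Up to isomorphism and interdefinability, the structure is $(D;0,1,2,\dots)$ together with finitely many $\emptyset$-definable sets of imaginaries as further sorts.

The theory of any structure satisfying $(\dagger)$ has its models classified by the number of unnamed elements of $D$. So it is uncountably categorical and not countably categorical, and the given structure is its prime model.

Any other model of $\mathrm{Th}(\mathcal A)$ has an unnamed $d\in D$. The element $w=\beta^{-1}(d,\dots,d)$ satisfies $P_\sigma(w)$ iff $\sigma\subset G$. So every copy of that model computes $G$. This argument applies to any structure satisfying $(\dagger)$ in which the $P_\sigma$ remain basic relations and $\beta$ remains definable.

**Step 3: hiding the coordinates.** We use a one-to-one form of Marker's extensions, following [Ma, GK]. Call a basic relation *auxiliary* if it is not one of the $P_\sigma$.

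Suppose the structure satisfies $(\dagger)$, its sorts are computable infinite sets, and it has finitely many auxiliary relations, all $Y'$-computable. We replace these relations by finitely many $Y$-computable ones.

Let $R\subseteq W$ be auxiliary, where $W$ is a product of sorts. Let $(R_t)$ be a $Y$-computable approximation to $R$. Put $V=W\times\omega$. Call $(w,s)\in V$ *live* if $s$ is least such that $w\in R_t$ for all $t\ge s$. Then

$$\pi=\{((w,s),w):(w,s)\text{ is live}\}$$

is the graph of a bijection from the live elements onto $R$.

The set of non-live elements is infinite and $Y$-c.e., and so is $(V\times W)\setminus\pi$. Enumerate these two sets by $Y$-computable injections $\iota:D\to V$ and $\kappa:V'\to V\times W$, where $V'$ is a new copy of $\omega$. Add the sorts $V$ and $V'$ and the graphs of $\iota$ and $\kappa$. Delete $R$.

The relation $\pi$ is definable as the complement of the range of $\kappa$, so $R$ remains definable. The maps $\pi$ and $\iota$ identify $V$ with $R\sqcup D$, and $\kappa$ identifies $V'$ with a definable subset of $V\times W$. Under these identifications, the new relations are definable in the old structure. So $(\dagger)$ is preserved.

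Do this for every auxiliary relation. Since $\beta$ is arithmetical, finitely many repetitions produce a computable structure. Make it one-sorted by taking the disjoint union of its sorts, with a predicate for each. By Step 2, its theory is as required in Theorem B. ∎
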